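\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara.} }
\newcommand{\R}{\mathbf{R}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\depth}{depth}

\title{\large\bf Andreotti--Grauert theorems in rigid-analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
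We prove the finiteness and vanishing theorems of Andreotti--Grauert for partially
proper rigid-analytic spaces, in any characteristic. Coherent cohomology in degrees
$\geqslant q$ is finite-dimensional on a $q$-convex space and vanishes on a
$q$-complete space. On a smooth $q$-concave space it is finite-dimensional in low
degrees. Convexity is measured by real Hessians in tropical coordinates. The local
input is Morse theory on $\R^N$, and the concave case is obtained by duality with
compact supports.
\end{abstract}

\tableofcontents

\section{Introduction}

\para We begin with the classical picture. Throughout, $K$ is a complete
non-Archimedean field with non-trivial valuation. \emph{It may have any
characteristic, and it need not be discretely valued or spherically complete.}
Coherent cohomology vanishes in positive degrees on a Stein space, and it is
finite-dimensional on a proper space. Over $\mathbf{C}$ these are theorems of Cartan
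and of Cartan--Serre; over $K$ both are due to Kiehl \cite{KiehlAB,KiehlFin}. In 1962,
Andreotti and Grauert \cite{AG} treated the complex spaces which lie between these two
extremes. Call a smooth function \emph{$q$-convex} if its Levi form has at most $q-1$
non-positive eigenvalues.

\begin{thm}[Andreotti--Grauert]\label{thm:AG}
Let $F$ be a coherent sheaf on a complex space $X$, and let $\varphi$ be an exhaustion
function. If $\varphi$ is $q$-convex outside a compact set, then $H^i(X,F)$ is
finite-dimensional for $i\geqslant q$. If $\varphi$ is $q$-convex everywhere, these
groups vanish. If $-\varphi$ is $q$-convex outside a compact set, then $H^i(X,F)$ is
finite-dimensional for $i<\depth F-q$.
\end{thm}

\para The problem considered here is to find the counterpart of Theorem~\ref{thm:AG}
over $K$. The theory of Stein spaces, which belongs to the case $q=1$, is well developed
\cite{KiehlAB,Lut,MP}. There is also a local theory of plurisubharmonic functions, due
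to Chambert-Loir--Ducros \cite{CLD} and Wu \cite{Wu}. To our knowledge, no version of
Theorem~\ref{thm:AG} has been available for $q\geqslant 2$. Two difficulties have to be
overcome.

The first is local. The complex proof straightens the boundary of a sublevel set inside
a small polydisc. Most points of a Berkovich space have no polydisc neighbourhood, and
there is no $\bar\partial$-resolution of a coherent sheaf. We reduce instead to
Reinhardt domains of large dimension and solve the \v{C}ech equation one monomial at a
time. Morse theory on $\R^N$ gives a bound on the solution which is independent of the
monomial.

The second is the meaning of strict convexity. A function such as $(\log|z|)^2$ is
strictly convex on the skeleton of $\mathbf{G}_m$ but locally constant off it, so it
cannot absorb every small perturbation. We therefore measure strictness against one
partition of unity. Over $\mathbf{C}$, a strictly plurisubharmonic function locally
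absorbs small multiples of any smooth function, so this choice is invisible there.

\para In this article an \emph{analytic space} is a separated, strictly $K$-analytic
Berkovich space without boundary which is countable at infinity. These correspond to
the partially proper rigid spaces with a countable admissible affinoid cover. The terms
in the following statement are explained directly after it.

\begin{thm}\label{thm:main}
Let $X$ be an analytic space, let $F$ be a coherent sheaf on $X$, and let
$q\geqslant1$.
\begin{enumerate}[(i)]
\item If $X$ is \emph{$q$-convex}, then $\dim_K H^i(X,F)<\infty$ for $i\geqslant q$.
\item If $X$ is \emph{$q$-complete}, then $H^i(X,F)=0$ for $i\geqslant q$.
\item If $X$ is $q$-complete and smooth of pure dimension $n$, and $F$ is locally free,
then $H^i_c(X,F)=0$ for $i\leqslant n-q$.
\item If $X$ is \emph{$q$-concave} and smooth of pure dimension, then
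$\dim_K H^i(X,F)<\infty$ for $i<\depth F-q$.
\end{enumerate}
\end{thm}

\para\label{par:defs} The notion of a \emph{$q$-convex function} is given in
Definition~\ref{defn:qconvex}. It is built from uniform limits of functions
$f(\log|z_1|,\dots,\log|z_N|)$, where the $z_j$ are analytic and the Hessian of $f$ has
at most $q-1$ negative eigenvalues.

In (i), we ask for $c_0<b\leqslant\infty$ and a continuous function
$\varphi:X\to[-\infty,b)$ such that $\{\varphi\leqslant c\}$ is compact for every
$c<b$, and $\varphi$ is $q$-convex on an open set containing $\{\varphi>c_0\}$.

In (ii) and (iii), we ask in addition that $\varphi$ be real-valued and $q$-convex on
all of $X$. Compact supports refer to the Berkovich topology.

In (iv), we ask for $-\infty\leqslant a<c_0$ and a continuous function
$\varphi:X\to(a,\infty]$ such that $\{\varphi\geqslant c\}$ is compact for every $c>a$,
and $\varphi$ is $q$-convex on an open set containing $\{\varphi<c_0\}$. The depth of
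$F$ is the minimum of the depths of its stalks at rigid points.

\para Parts (i) and (ii) allow arbitrary singularities, and their range of degrees is
optimal (Example~\ref{ex:torus}). No algebraicity is assumed. As an application we
obtain the Andreotti--Grauert vanishing theorem for line bundles: if $L$ is a line
bundle with a $q$-convex metric on a proper space $X$, then
$H^i(X,F\otimes L^m)=0$ for $i\geqslant q$ and $m\gg0$
(Corollary~\ref{cor:line}).

\para The article is arranged as follows.

In \S\ref{sec:frechet} we collect the functional analysis. The arguments are the
classical ones of Cartan--Serre and of \cite{AG}, checked over $K$.

In \S\ref{sec:morse} we prove the required statements in real topology, and in
\S\ref{sec:reinhardt} we use them to compute the cohomology of Reinhardt domains. This
is the core of the proof. Computing a weight space by the cohomology of a half-space
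section is a familiar device from toric geometry \cite{Dem}. Here we use all parallel
half-spaces at once, and this is what controls the norms.

In \S\ref{sec:qconvex} we define $q$-convex functions, prove the local vanishing and
approximation theorem, and give examples.

In \S\ref{sec:global} we prove parts (i) and (ii) of Theorem~\ref{thm:main} by
Grauert's method of bumps \cite{Gra,AG}.

In \S\ref{sec:duality} we prove parts (iii) and (iv). We use Serre duality for Stein
domains \cite{Chi,vdP,Bey} and dualize the \v{C}ech complex, as Andreotti--Kas
\cite{AK} do over $\mathbf{C}$.

\para We do not prove a converse to (ii), and we prove (iv) only for smooth spaces. Our
condition on the Hessian is imposed on an ambient box in $\R^N$. We do not know whether
a condition on the tropicalization alone would suffice.

\section{Fr\'echet topologies on cohomology}\label{sec:frechet}

\para In this section we fix an analytic space $X$ and a coherent sheaf $F$, and we
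write $H^i(D):=H^i(D,F)$. All open subsets in this article are countable at infinity,
and all affinoids are strict. Coherent cohomology is the same in the Berkovich topology
and in the $G$-topology \cite[1.3.6]{Ber93}.

\para\label{par:open} Let $D\subseteq X$ be open and let $\cU$ be a countable family of
affinoids in $D$ whose interiors cover $D$. The \v{C}ech complex $C^\bullet(\cU)$ of
$F$ is a complex of Fr\'echet spaces. It computes $H^\bullet(D)$, which thereby
acquires a topology, not always Hausdorff.

If a continuous map $A^\bullet\to B^\bullet$ of Fr\'echet complexes is surjective on
$H^i$, then it is open on $H^i$. To see this, apply the open mapping theorem to
$Z^i(A)\oplus B^{i-1}\to Z^i(B)$. It follows that the topology on $H^i(D)$ does not
depend on $\cU$.

\begin{defn}
Open subsets $D_1\subseteq D_0$ form a \emph{$q$-Runge pair} $(D_0,D_1)$ for $F$ if
$H^i(D_0)=H^i(D_1)=0$ for $i\geqslant q$, and $H^{q-1}(D_0)\to H^{q-1}(D_1)$ has dense
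image.
\end{defn}

\begin{lem}\label{lem:ML}
Let $D$ be the union of an increasing sequence of open sets $D_k$, and fix $j$. Suppose
that for every $k$ there is $k'\geqslant k$ such that, for all $l\geqslant k'$, the
image of $H^j(D_l)$ in $H^j(D_k)$ is dense in the image of $H^j(D_{k'})$. Then the same
holds with $D$ in place of $D_l$, and $H^{j+1}(D)\to\lim_k H^{j+1}(D_k)$ is bijective.
\end{lem}

\begin{proof}
Choose nested covers $\cU_k$ of the $D_k$. The maps
$C^\bullet(\cU_{k+1})\to C^\bullet(\cU_k)$ are surjective, and their limit computes
$H^\bullet(D)$. Since coboundaries lift, the hypothesis also holds for the Fr\'echet
spaces of cocycles $Z^j(\cU_k)$. The topological Mittag-Leffler theorem
(\cite[II, \S3, no.~5]{Bou}, \cite[$0_{\mathrm{III}}$, 13.2.4]{EGA}) gives the density
statement and $\lim^1Z^j(\cU_k)=0$. Hence $\lim^1H^j(D_k)=0$, and we conclude by the
Milnor sequence.
\end{proof}

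\begin{cor}\label{cor:ML}
For $a=0,1$ let $D_a$ be the union of open sets $D_a(s)$ which increase as
$s\downarrow0$, with $D_1(s)\subseteq D_0(s)$. Suppose that for every $s>0$:
\begin{enumerate}[(a)]
\item $H^i(D_a(s/3))\to H^i(D_a(s))$ is zero for $i\geqslant q$ and $a=0,1$;
\item if $0\leqslant a'\leqslant a\leqslant1$ and $r>0$ is small enough, then the image
of $H^{q-1}(D_a(s/3))$ in $H^{q-1}(D_a(s))$ lies in the closure of the image of
$H^{q-1}(D_{a'}(r))$.
\end{enumerate}
Then $(D_0,D_1)$ is a $q$-Runge pair.
\end{cor}

\begin{proof}
By (a), and by (b) with $a'=a$, Lemma~\ref{lem:ML} applies to $D_a$ for every
$j\geqslant q-1$. This gives the vanishing.

Let $\xi\in H^{q-1}(D_1)$ and fix $s$. By (b), $\xi|_{D_1(s)}$ is a limit of classes
defined on $D_0(s/3)$. By Lemma~\ref{lem:ML}, each of those restricts on $D_0(s)$ to a
limit of classes defined on $D_0$. So on every $D_1(s)$, the class $\xi$ is a limit of
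classes from $D_0$. The \v{C}ech complex of $D_1$ is the topological limit of those of
the $D_1(s)$, and coboundaries lift. Hence the same is true on $D_1$.
\end{proof}

\begin{lem}\label{lem:MV}
Let $A,B\subseteq X$ be open, and suppose that $(B,A\cap B)$ is a $q$-Runge pair. Then
$H^i(A\cup B)\to H^i(A)$ is surjective for $i=q$ and bijective for $i>q$. If
$H^q(A\cup B)$ is Hausdorff, then this map is bijective for $i=q$ and has dense image
for $i=q-1$.
\end{lem}

\begin{proof}
The first assertion is immediate from the Mayer--Vietoris sequence. Choose covers
$\cU_A$ and $\cU_B$ whose common part $\cU_{AB}$ covers $A\cap B$. The sequence comes
from the surjection of Fr\'echet complexes
$C^\bullet(\cU_A)\oplus C^\bullet(\cU_B)\to C^\bullet(\cU_{AB})$, whose kernel receives
a continuous quasi-isomorphism from $C^\bullet(\cU_A\cup\cU_B)$. So the boundary map
$H^{q-1}(A\cap B)\to H^q(A\cup B)$ is continuous. It kills the dense image of
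$H^{q-1}(B)$. If its target is Hausdorff it is therefore zero, which gives injectivity
in degree $q$.

In that case $H^{q-1}(A)\oplus H^{q-1}(B)\to H^{q-1}(A\cap B)$ is surjective, hence
open by Paragraph~\ref{par:open}. Given $\xi\in H^{q-1}(A)$, choose
$\eta\in H^{q-1}(B)$ close to $\xi$ on $A\cap B$. On $A\cap B$ we can write
$\eta-\xi=\xi'-\eta'$, with $\xi'\in H^{q-1}(A)$ small and $\eta'\in H^{q-1}(B)$. Then
$\xi+\xi'$ extends to $A\cup B$.
\end{proof}

\begin{lem}\label{lem:CS}
Let $D'$ be a relatively compact open subset of an open set $D$. If
$H^i(D)\to H^i(D')$ is surjective, then $H^i(D')$ is finite-dimensional and Hausdorff.
\end{lem}

\begin{proof}
Since $X$ has no boundary, there are finite families $\cV=(V_j)$ and $\cV'=(V'_j)$ of
affinoids in $D$ such that $V'_j\Subset_K V_j$ and the interiors of the $V_j'$ cover
$\overline{D'}$. The relation $\Subset_K$ passes to intersections because $X$ is
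separated. Choose a cover $\cU$ of $D'$ which refines $\cV'$.

Closed subspaces of a Banach space of countable type are complemented
\cite[\S2.7]{BGR}. If $V'\Subset_K V$, it follows that $F(V)$ is a direct summand of a
sum of Tate algebras whose monomials tend to zero in $F(V')$. So the restriction
$C^i(\cV)\to C^i(\cV')$ has the form $x\mapsto\sum_k\lambda_k(x)y_k$, where
$(\lambda_k)$ is a bounded sequence of functionals and $y_k\to0$. Composing with a
projection onto $Z^i(\cV')$, we see that the restriction
$\kappa:Z^i(\cV)\to Z^i(\cU)$ has this form too, now with $y_k\in Z^i(\cU)$.

By hypothesis $\kappa+d:Z^i(\cV)\oplus C^{i-1}(\cU)\to Z^i(\cU)$ is surjective, hence
open. Write $y_k=\kappa(x_k)+de_k$ with $x_k\to0$ and $e_k\to0$, and put
$Tx=\sum\lambda_k(x)x_k$. Then $\kappa\circ(1-T)$ takes values in the coboundaries. The
operator $T$ is the sum of an operator of finite rank and one of norm $<1$, so $1-T$
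has finite-dimensional cokernel. This proves finiteness. Finally, a continuous map of
Fr\'echet spaces with finite-dimensional cokernel has closed image.
\end{proof}

\section{Morse theory on tropical boxes}\label{sec:morse}

\para This section is purely topological. Cohomology means sheaf cohomology with
coefficients in an abelian group $M$. The cohomology of a compact pair is the colimit
of the cohomology of its neighbourhoods. A smooth function on an open subset of $\R^N$
has \emph{index $<q$} if its Hessian has at most $q-1$ negative eigenvalues at every
point.

\begin{lem}\label{lem:morse}
Let $\Omega\subseteq\R^N$ be open and convex, and let $P\subset\Omega$ be a product of
compact intervals. Let $f$ have index $<q$ on $\Omega$ and let $\chi_0\leqslant\chi_1$
be convex on $\Omega$. Put $\Sigma_a=\{x\in P:f+\chi_a\leqslant0\}$. Then
$H^i(\Sigma_0,\Sigma_1;M)=0$ for $i\geqslant q$.
\end{lem}

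\begin{proof}
Let $O_a$ be a neighbourhood of $\Sigma_a$. It suffices to find a compact pair
$(S_0,S_1)$ with $\Sigma_a\subseteq S_a\subseteq O_a$ which has no cohomology in
degrees $\geqslant q$.

Choose a product of open intervals $\Omega'$ with $P\subset\Omega'\Subset\Omega$, and a
smooth proper convex function $\theta\geqslant0$ on $\Omega'$ which vanishes exactly on
$P$. Let $\tilde\chi_0\leqslant\tilde\chi_1$ be mollifications of $\chi_0,\chi_1$. On
$\Omega'$ put
\[
g_a=f+\tilde\chi_a+\eta|x|^2+C\theta-\delta_a,\qquad S_a=\{g_a\leqslant0\}.
\]
Take $\delta_0>\delta_1>0$ small, take $\eta>0$ and the error of mollification much
smaller, and take $C$ large. Then $S_a$ is compact and
$\Sigma_a\subseteq S_a\subseteq O_a$. By Sard's theorem we may adjust $\delta_a$ so
that $0$ is a regular value of $g_a$.

We have $g_1>g_0$. Put $h=g_0/(g_1-g_0)$, so that $S_0=\{h\leqslant0\}$ and
$S_1=\{h\leqslant-1\}$. For $g_s=(1-s)g_0+sg_1$ we have $h+s=g_s/(g_1-g_0)$. Hence at a
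critical point of $h$ with value $-s\in[-1,0]$,
\[
\Hess h=(g_1-g_0)^{-1}\Hess g_s .
\]
The function $g_s-f$ has positive definite Hessian, so this form is positive definite
on a subspace of codimension $\leqslant q-1$. A $C^2$-small perturbation of $h$,
supported in $\{-1<h<0\}$, is then a Morse function there with all indices
$\leqslant q-1$. So $S_0$ is obtained from $S_1$, up to homotopy, by attaching cells of
dimension $\leqslant q-1$.
\end{proof}

\para\label{par:box} Analytic functions may vanish, so we must allow coordinates equal
to $-\infty$. An \emph{open box} is a product $\Omega\subseteq[-\infty,\infty)^N$ of
intervals $(a,b)$ or $[-\infty,b)$. A \emph{compact box} is a product of intervals
$[a,b]$ with $a\geqslant-\infty$ and $b\in\R$. A continuous real function on $\Omega$
is \emph{flat} if, near each point, it does not depend on the coordinates which equal
$-\infty$ at that point. We call a function on $\Omega$ smooth, convex, or of index
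$<q$ if it is flat and has that property on $\Omega\cap\R^N$.

For any compact subset of $\Omega$ there is a smooth proper convex function
$\vartheta=\sum\vartheta_j(x_j)\geqslant0$ which vanishes on it. By composing
$\vartheta$ with a convex increasing function fixing $0$, we can make it grow at
infinity as fast as we wish.

\para For $m\in\mathbf{Z}^N$ and $t\in\R$ define open subsets of $[-\infty,\infty)^N$
by
\[
W_m=\{x: x_j>-\infty\text{ whenever }m_j<0\},\qquad
W_{m,t}=\{x\in W_m:\langle m,x\rangle<t\},
\]
with the convention $0\cdot(-\infty)=0$.

\begin{lem}\label{lem:halfspace}
Let $\Omega$ be an open box, let $f$ have index $<q$ on $\Omega$, and let
$\chi_0\leqslant\chi_1$ be convex. Put $\Sigma_a=\{f+\chi_a\leqslant0\}$ and assume
that $\Sigma_0$ is compact. Then:
\begin{enumerate}[(i)]
\item $H^i(\Sigma_0,\Sigma_0\setminus W_{m,t};M)=0$ for $i\geqslant q$;
\item $H^i(\sigma,\sigma\setminus W_{m,t};M)=0$ for $i\geqslant1$ and every compact box
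$\sigma$;
\item $H^i(\Sigma_0,\Sigma_1\cup(\Sigma_0\setminus W_m);M)=0$ for $i\geqslant q$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a compact box $P\subset\Omega$ containing $\Sigma_0$, and an upper bound $C$ for
the coordinates on $P$. By \emph{raising $x_j$ to $-R_j$} we mean the homotopy
$x_j\mapsto\max(x_j,\tau)$, for $\tau\in[-\infty,-R_j]$. For $R_j$ large this preserves
$P$. By compactness it also preserves the values on $P$ of any given finite set of flat
functions. Raising all the coordinates retracts $P$ onto a box $P'\subset\R^N$.

(i): First raise the coordinates with $m_j\geqslant0$ to $-R$. This preserves the
complement of $W_{m,t}$. Then raise the coordinates with $m_j<0$ to $-R'$, where
$R'\gg R$. A point which moves during this second stage has throughout a coordinate
$x_j\leqslant-R'$ with $m_j<0$, while the other terms of $\langle m,x\rangle$ are
bounded below independently of $R'$. So it stays outside $W_{m,t}$. Our pair is
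therefore homotopy equivalent to
\[
\big(\Sigma_0\cap P',\ \Sigma_0\cap P'\cap\{\langle m,x\rangle\geqslant t\}\big).
\]
The second set is the decreasing intersection, as $k\to\infty$, of the sets
$\{x\in P':f+\chi_0+k\max(0,t-\langle m,x\rangle)\leqslant0\}$. Now apply
Lemma~\ref{lem:morse}.

(ii): The same homotopy retracts this pair onto a pair of compact convex sets, the
second of which may be empty.

(iii): Put $\ell=\sum_{m_j<0}(x_j-C)$ and
$\chi^\varepsilon=\max(\chi_0,\chi_1+\varepsilon\ell)$. This function is convex. It is
flat because it equals $\chi_0$ near $\{\ell=-\infty\}$. As $\varepsilon\downarrow0$,
the sets $\Sigma^\varepsilon=\{f+\chi^\varepsilon\leqslant0\}$ decrease to
$\Sigma_1\cup(\Sigma_0\setminus W_m)$. Each pair $(\Sigma_0,\Sigma^\varepsilon)$
retracts onto its intersection with a box $P'$ as above, to which
Lemma~\ref{lem:morse} applies.
\end{proof}

\section{Reinhardt domains}\label{sec:reinhardt}

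\para Fix a pseudo-uniformizer $\varpi\in K$ and normalize the logarithm by
$\log|\varpi|=-1$. The map
$\Log=(\log|z_1|,\dots,\log|z_N|):\mathbf{A}^{N,\mathrm{an}}\to[-\infty,\infty)^N$ is
continuous and proper. We write $T(S):=\Log^{-1}(S)$.

Call a compact box $\sigma$ \emph{rational} if its finite endpoints are rational. Then
$T(\sigma)$ is affinoid. The monomials $z^m$ with $\sigma\subset W_m$ form an
orthogonal basis of $\cO(T(\sigma))$ for the supremum norm, and
$\log\|z^m\|=\max_\sigma\langle m,x\rangle$.

\para\label{par:weights} Let $\Pi$ be a finite family of rational boxes, with union
$|\Pi|$. Let $C^\bullet(\Pi)$ be the \v{C}ech complex of $\cO$ for the affinoids
$T(\sigma)$, $\sigma\in\Pi$. It is the completed orthogonal direct sum of the
subcomplexes $C^\bullet_m(\Pi)$ spanned by the monomials $z^m$.

Let $\cA_m$ be the subsheaf of the constant sheaf $K$ on $[-\infty,\infty)^N$ whose
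stalk is
\[
\{a\in K:\log|a|+\langle m,x\rangle<0\}
\]
at $x\in W_m$, and zero elsewhere. Write $M_W$ for the extension by zero of a constant
sheaf on an open set $W$, and put $K^{t}=\{a:\log|a|\leqslant-t\}$. Then $\cA_m$ is the
sum of the subsheaves $(K^t)_{W_{m,t}}$. The partial sum over $t_1>\dots>t_k$ has a
filtration with quotients $(K^{t_j}/K^{t_{j-1}})_{W_{m,t_j}}$, where $K^{t_0}=0$. On a
compact space, cohomology commutes with filtered colimits. So parts (i) and (ii) of
Lemma~\ref{lem:halfspace} give
\begin{equation}\label{eq:Am}
H^i(\Sigma_0,\cA_m)=0\quad(i\geqslant q),\qquad H^i(\sigma,\cA_m)=0\quad(i\geqslant1).
\end{equation}
The sections of $\cA_m$ on a box $\sigma\subset W_m$ are the $a\in K$ with
$\|az^m\|<1$ on $T(\sigma)$. On any other box there are no nonzero sections. By Leray's
theorem for finite closed covers, \emph{the open unit ball of $C_m^\bullet(\Pi)$
computes $H^\bullet(|\Pi|,\cA_m)$}. After inverting $\varpi$ we see that
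$C_m^\bullet(\Pi)$ computes $H^\bullet(|\Pi|,K_{W_m})$.

\begin{prop}\label{prop:reinhardt}
Let $\Omega$ be an open box, let $f$ have index $<q$ on $\Omega$, and let
$\chi_0\leqslant\chi_1$ be convex. Put $G_a=\{f+\chi_a<0\}$ and assume that $G_0$ is
relatively compact in $\Omega$. Then $(T(G_0),T(G_1))$ is a $q$-Runge pair for every
coherent sheaf $F$ on $T(\Omega)$.
\end{prop}

\begin{proof}
For $s>0$ put $G_a(s)=\{f+\chi_a<-s\}$ and $\Sigma_a(s)=\{f+\chi_a\leqslant-s\}$. The
latter sets are compact. We first take $F=\cO$ and check the hypotheses of
Corollary~\ref{cor:ML} for the sets $T(G_a(s))$. It is enough to treat $a=1$ and
$a'=0$, since the other cases follow by taking $\chi_0=\chi_1$.

Choose finite families $\Pi'\subseteq\Pi$ of rational boxes such that the interiors of
the members of $\Pi'$ cover $\Sigma_1(s)$, and
\[
|\Pi'|\subseteq\Sigma_1(s/2)\subseteq|\Pi|\subseteq G_1(s/3).
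\]
The restriction from $T(G_1(s/3))$ to $T(G_1(s))$ factors through the cohomology of
$C^\bullet(\Pi)\to C^\bullet(\Pi')$. Let $c=\sum c_m\in C^i(\Pi)$ be a cocycle. Each
$c_m$ is a cocycle, and $\|c_m\|\to0$.

\emph{Step 1: vanishing.} Let $i\geqslant q$. The map
$H^i(|\Pi|,\cA_m)\to H^i(|\Pi'|,\cA_m)$ factors through $H^i(\Sigma_1(s/2),\cA_m)$,
which is zero by \eqref{eq:Am}. If $c_m\neq0$, rescale it by a power of $\varpi$ so
that its norm lies in $[|\varpi|,1)$. By Paragraph~\ref{par:weights} we obtain
$b_m\in C_m^{i-1}(\Pi')$ with
\[
db_m=c_m|_{\Pi'},\qquad \|b_m\|\leqslant|\varpi|^{-1}\|c_m\|.
\]
The constant does not depend on $m$. So $b=\sum b_m$ converges and $db=c|_{\Pi'}$. This
is condition (a).

\emph{Step 2: approximation.} Let $i=q-1$ and $0<r<s/2$. Choose a family
$\Pi_0\supseteq\Pi'$ of rational boxes with
$\Sigma_0(r)\subseteq|\Pi_0|\subseteq\Sigma_0(r/2)$. By
Lemma~\ref{lem:halfspace}(iii), applied to $\chi_0+r/2\leqslant\chi_1+s/2$, the map
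\[
H^{q-1}(\Sigma_0(r/2),K_{W_m})\to H^{q-1}(\Sigma_1(s/2),K_{W_m})
\]
is surjective. Hence the class of each $c_m|_{\Pi'}$ comes from
$H^{q-1}(C^\bullet_m(\Pi_0))$. So on $T(G_1(s))$, every finite sum of the $c_m$
represents the restriction of a class on $T(G_0(r))$. These sums converge to $c$, which
gives condition (b).

\emph{Step 3: general $F$.} Choose a rational box $P\subset\Omega$ containing $G_0$. On
the affinoid $T(P)$ there is an exact sequence $0\to F'\to\cO^k\to F\to0$ with $F'$
coherent. For $i\geqslant q$ it gives $H^i(T(G_a),F)\cong H^{i+1}(T(G_a),F')$. The
cohomological dimension of $T(G_a)$ is at most $N$ \cite[1.2.18]{Ber93}, so the
vanishing follows for all $F$ by descending induction on $i$. In particular
$H^q(T(G_1),F')=0$. Thus $H^{q-1}(T(G_1),\cO^k)\to H^{q-1}(T(G_1),F)$ is a continuous
surjection, and density for $F$ follows from density for $\cO$.
\end{proof}

\section{$q$-convex functions}\label{sec:qconvex}

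\para Let $X$ be an analytic space. A \emph{chart} is an open subset $U\subseteq X$
which admits a finite morphism $w:U\to T(\Omega_w)$ for some open box $\Omega_w$. Since
$X$ has no boundary, the open subsets which admit a closed immersion into an open
polydisc form a basis of its topology \cite[\S2.5]{Ber90}. In particular so do the
charts.

\begin{defn}
Let $U\subseteq X$ be open. We write $\cQ_q(U)$ for the set of continuous functions
$u:U\to\R$ with the following property. On every compact $Z\subset U$, the function $u$
is a uniform limit of functions $f\circ\Log\circ z$, where $z$ is a morphism from a
neighbourhood of $Z$ to some $T(\Omega)$, and $f$ is a smooth function of index $<q$ on
the open box $\Omega$.
\end{defn}

\para The morphism $z$ and the dimension of $\Omega$ may vary with the approximation.
For $q=1$ this is a form of the approximable plurisubharmonic functions of \cite{CLD}.
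By taking products of boxes one sees that $\cQ_1(U)$ is a convex cone and that
$\cQ_q(U)+\cQ_1(U)\subseteq\cQ_q(U)$. These classes are stable under pullback. The next
result is the local form of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:local}
Let $U$ be a chart, let $u\in\cQ_q(U)$, and let $v_0\leqslant v_1$ belong to
$\cQ_1(U)$. Put $D_a=\{u+v_a<0\}$. Then $(D_0,D_1)$ is a $q$-Runge pair for every
coherent sheaf $F$ on $U$.
\end{thm}

\begin{proof}
The map $\Log\circ w$ is proper. By Paragraph~\ref{par:box} there is a smooth convex
$\theta\geqslant1$ on $\Omega_w$ whose pullback to $U$, again written $\theta$,
satisfies $\theta/(1+|u|+|v_0|+|v_1|)\to\infty$ at infinity. The sets
$D_a(s)=\{u+v_a+s\theta<0\}$ are relatively compact in $U$, and they exhaust $D_a$ as
$s\downarrow0$. We claim that for $0<s_0\leqslant s_1$ there is a $q$-Runge pair
$(E_0,E_1)$ with
\begin{equation}\label{eq:sandwich}
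D_a(3s_a)\subseteq E_a\subseteq D_a(s_a)\qquad(a=0,1).
\end{equation}
Apply the claim with $s_1=s/3$ and $s_0=r/3$ to each of the pairs $(v_0,v_1)$,
$(v_0,v_0)$ and $(v_1,v_1)$. This gives the hypotheses of Corollary~\ref{cor:ML}, and
hence the Theorem.

To prove the claim, let $Z$ be the closure of $D_0(s_0)$. Choose an open box
$\Omega'\Subset\Omega_w$ such that $U'=w^{-1}T(\Omega')$ contains $Z$. Approximate
$u,v_0,v_1$ on $\overline{U'}$ with error less than $s_0/2$. Let $z:U'\to T(\Omega)$ be
the product of $w:U'\to T(\Omega')$ with the three morphisms used in these
approximations. It is finite, because $w$ is finite. The three approximations are
pulled back from a function $f$ of index $<q$ and convex functions $\chi_0,\chi_1$ on
$\Omega$. Since $v_0\leqslant v_1$, we may replace $\chi_1$ by $\max(\chi_0,\chi_1)$
and keep the same bound on the error.

Choose a convex $\theta'\geqslant0$ on $\Omega$ which vanishes on $\Log z(Z)$, and
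which grows so fast that the sets
\[
G_a=\{f+\chi_a+2s_a\theta+\theta'<0\}
\]
are relatively compact in $\Omega$. Put $E_a=z^{-1}T(G_a)$. On $U'$ the functions
$f+\chi_a$ and $u+v_a$ differ by less than $s_0\leqslant s_a\theta$. Together with
$D_a(3s_a)\subseteq Z$, this gives \eqref{eq:sandwich}. Finally,
$H^i(E_a,F)=H^i(T(G_a),z_*F)$ as topological vector spaces, so
Proposition~\ref{prop:reinhardt} shows that $(E_0,E_1)$ is a $q$-Runge pair.
\end{proof}

\begin{defn}\label{defn:qconvex}
Let $X^\circ\subseteq X$ be open. A function $\varphi:X^\circ\to\R$ is
\emph{$q$-convex} if there are a locally finite continuous partition of unity
$(\rho_\alpha)$ on $X^\circ$, charts $U_\alpha\subseteq X^\circ$ containing
$\operatorname{supp}\rho_\alpha$, and decompositions
$\varphi|_{U_\alpha}=u_\alpha+\psi_\alpha$, such that:
\begin{enumerate}[(i)]
\item $u_\alpha\in\cQ_q(U_\alpha)$;
\item for all $\alpha,\beta$ one has $\psi_\alpha+t\rho_\beta\in\cQ_1(U_\alpha)$
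whenever $|t|$ is small enough.
\end{enumerate}
\end{defn}

\begin{example}\label{ex:torus}\normalfont
Let $Y\to B$ be an affinoid torus fibration \cite{KS}. Thus $B$ is a manifold with an
integral affine structure, and the map is locally of the form $T(\Omega)\to\Omega$ with
$\Omega\subset\R^N$. Let $X\to Y$ be finite. Suppose that $f:B\to\R$ is smooth and that
its Hessian has at most $q-1$ non-positive eigenvalues at each point. Then the pullback
of $f$ to $X$ is $q$-convex. Indeed, take a smooth partition of unity subordinate to
small boxes, and on each box take $\psi_\alpha=\eta_\alpha|x|^2$ with $\eta_\alpha>0$
small.

For instance, $X=T(\R^q\setminus\{0\})$ is $q$-complete, using $f=|x|^2+|x|^{-2}$. Each
monomial gives a constant direct summand of $\Log_*\cO$, and hence a copy of
$H^{q-1}(S^{q-1},K)$ in $H^{q-1}(X,\cO)$. So $H^{q-1}(X,\cO)$ is infinite-dimensional,
and the range $i\geqslant q$ in Theorem~\ref{thm:main} cannot be enlarged.
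\end{example}

\begin{example}\normalfont
If $v_1,\dots,v_q\in\cQ_1(U)$, then $\min(v_1,\dots,v_q)\in\cQ_q(U)$. Indeed, for
smooth convex $\chi_j$ the functions $f_\lambda=-\lambda^{-1}\ln\sum_j
e^{-\lambda\chi_j}$ converge uniformly to $\min_j\chi_j$ as $\lambda\to\infty$. On the
subspace $\{d\chi_1=\dots=d\chi_q\}$, which has codimension $\leqslant q-1$, the
Hessian of $f_\lambda$ is a convex combination of the $\Hess\chi_j$.
\end{example}

\begin{example}\normalfont
Call $\psi$ \emph{strictly plurisubharmonic} on $U$ if, for every piecewise
$\mathbf{Q}$-linear function $\rho$ on $X^\circ$ in the sense of \cite{GM}, one has
$\psi+t\rho\in\cQ_1(U)$ for $|t|$ small. Any function which is locally the sum of an
element of $\cQ_q$ and a strictly plurisubharmonic function is $q$-convex, because
piecewise linear partitions of unity exist. To construct them, use closed immersions
$w$ into open unit polydiscs to form the compactly supported functions
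$\min(1,\max(0,-C\log\max_j|w_j|-1))$. Choose a locally finite sequence $\sigma_k$ of
these with $\sum\sigma_k\geqslant1$, and put
$\rho_k=\min(1,\sum_{j\leqslant k}\sigma_j)-\min(1,\sum_{j<k}\sigma_j)$.

Such $\psi$ exist locally if $K$ has a countable dense subfield; compare \cite{Wu}. On
an affinoid, every piecewise linear function is a linear combination of functions
$\log\max_j|g_j|$, where the $g_j$ generate the unit ideal. These belong to $\cQ_1$,
and there are only countably many of them. Any uniformly convergent positive
combination of all of them will do.
\end{example}

\section{Finiteness and vanishing}\label{sec:global}

\para\label{par:bumps} We now set up the bumps, which serve for both the convex and the
concave case. Let $\varphi:X\to[-\infty,\infty]$ be continuous, and $q$-convex on an
open set $X^\circ$. Let $I\subset\R$ be a compact interval such that $\varphi^{-1}(I)$
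is a compact subset of $X^\circ$. With notation as in Definition~\ref{defn:qconvex},
let $J$ be the finite set of $\beta$ for which $\operatorname{supp}\rho_\beta$ meets
$\varphi^{-1}(I)$. As $\cQ_1$ is a convex cone, for all small $\varepsilon>0$ we have
\[
\psi_\alpha-\sum_{\beta\in J}t_\beta\rho_\beta\in\cQ_1(U_\alpha)
\qquad(\alpha\in J,\ t\in[0,\varepsilon]^J).
\]
For $[c,c+\varepsilon]\subseteq I$ and $t\in[0,\varepsilon]^J$, put
\[
A_c(t)=\{\varphi<c\}\cup\Big\{x\in X^\circ:\varphi(x)<c+\sum_{\beta\in J}t_\beta\rho_\beta(x)\Big\}.
\]
Since $\sum_J\rho_\beta=1$ on $\varphi^{-1}(I)$, we have
$A_c(s,\dots,s)=\{\varphi<c+s\}$ for $0\leqslant s\leqslant\varepsilon$.

\begin{lem}\label{lem:bump}
Suppose that $t\leqslant t'$ differ only in the coordinate $\alpha$. Then
$A_c(t')\setminus A_c(t)$ is relatively compact in $U_\alpha$. For every chart
$U\subseteq U_\alpha$, the pair $(A_c(t')\cap U,A_c(t)\cap U)$ is $q$-Runge for every
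coherent sheaf on $U$.
\end{lem}

\begin{proof}
The difference lies in the compact set
$\operatorname{supp}\rho_\alpha\cap\varphi^{-1}(I)$. For the second assertion, apply
Theorem~\ref{thm:local} with $u=u_\alpha-c$,
$v_0=\psi_\alpha-\sum t'_\beta\rho_\beta$ and
$v_1=\psi_\alpha-\sum t_\beta\rho_\beta$.
\end{proof}

\begin{thm}\label{thm:convex}
Let $X$ be $q$-convex, with $\varphi$, $c_0$ and $b$ as in Paragraph~\ref{par:defs},
and let $F$ be coherent. Put $X_c=\{\varphi<c\}$. For $c_0<c<b$, the restriction
$H^i(X,F)\to H^i(X_c,F)$ is an isomorphism of finite-dimensional vector spaces for
$i\geqslant q$, and it has dense image for $i=q-1$.
\end{thm}

\begin{proof}
Fix a compact interval $I\subset(c_0,b)$, and take $\varepsilon$ and $c$ as in
Paragraph~\ref{par:bumps}. In the situation of Lemma~\ref{lem:bump}, put $A=A_c(t)$ and
$B=A_c(t')\cap U_\alpha$. Then $A\cup B=A_c(t')$, and $(B,A\cap B)$ is a $q$-Runge
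pair, so Lemma~\ref{lem:MV} applies. Increasing one coordinate at a time, we find that
\[
H^i(X_{c+\varepsilon},F)\to H^i(A_c(t),F)
\]
is surjective for $i\geqslant q$ and every $t$. If $t\in[0,\varepsilon)^J$, then
$A_c(t)$ is relatively compact in $X_{c+\varepsilon}$. By Lemma~\ref{lem:CS},
$H^i(A_c(t),F)$ is then finite-dimensional and Hausdorff for $i\geqslant q$.

The second part of Lemma~\ref{lem:MV} now applies to every step inside
$[0,\varepsilon)^J$. So for $0\leqslant s<\varepsilon$, the map
$H^i(X_{c+s},F)\to H^i(X_c,F)$ is bijective for $i\geqslant q$ and has dense image for
$i=q-1$. The number $\varepsilon$ depends only on $I$. Composing finitely many such
maps, we get the same conclusion for $H^i(X_{c'},F)\to H^i(X_c,F)$ whenever
$c_0<c<c'<b$. Let $c'\to b$ and apply Lemma~\ref{lem:ML} for each $j\geqslant q-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
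Part (i) is contained in Theorem~\ref{thm:convex}. For (ii), take
$c_0<c<\min\varphi$, so that $X_c$ is empty.
\end{proof}

\para Let $L$ be a line bundle on a proper space $X$. We call a continuous metric on
$L$ \emph{$q$-convex} if there is a finite partition of unity subordinate to charts
$U_\alpha$ with frames $e_\alpha$, such that the weights $-\log\|e_\alpha\|$ have
decompositions $u_\alpha+\psi_\alpha$ as in Definition~\ref{defn:qconvex}.

\begin{cor}\label{cor:line}
If $L$ has a $q$-convex metric and $F$ is coherent, then $H^i(X,F\otimes L^m)=0$ for
all $i\geqslant q$ and $m\gg0$.
\end{cor}

\begin{proof}
Let $p:Y\to X$ be the total space of $L^{-1}$, and let $\varphi=\log\|\cdot\|$ on $Y$.
The complement of the zero section is covered by the charts
$U_\alpha\times\mathbf{G}_m^{\mathrm{an}}$. On these,
$\varphi=u_\alpha+(\psi_\alpha+\log|\tau|)$, where $\tau$ is the fibre coordinate. So
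$Y$ is $q$-convex. Multiplication by powers of $\tau$, and restriction to the $k$th
infinitesimal neighbourhood of the zero section, exhibit
$\bigoplus_{m=0}^kH^i(X,F\otimes L^m)$ as a direct summand of $H^i(Y,p^*F)$, for every
$k$. The latter space is finite-dimensional for $i\geqslant q$, and only the degrees
$i\leqslant\dim X$ need to be considered.
\end{proof}

\section{Duality and the concave case}\label{sec:duality}

\para\label{par:serre} In this section $X$ is smooth of pure dimension $n$. We write
$\omega=\Omega^n_X$, and a prime denotes the continuous dual. A \emph{Stein domain} is
an open subset which admits a closed immersion into an open polydisc. Stein domains
form a basis of the topology which is stable under finite intersections.

We use the following theorem of Chiarellotto, van der Put and Beyer
\cite{Chi,vdP,Bey}. If $E$ is a vector bundle on a Stein domain $V$, then
$H^j_c(V,E)=0$ for $j\neq n$, and the trace induces an isomorphism
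\[
H^n_c(V,E)\cong\Gamma(V,E^\vee\otimes\omega)',
\]
compatibly with inclusions of Stein domains. For a relative and functorial form of this
duality, see Soor \cite[Theorem 1.2]{Soor}. We also use the Hahn--Banach theorem, which
holds over every $K$ for locally convex spaces of countable type \cite[\S4.2]{PGS}.

\begin{lem}\label{lem:dual}
Let $E$ be a vector bundle on an open set $D\subseteq X$, and suppose that
$H^i(D,E^\vee\otimes\omega)=0$ for $i\geqslant q$. Then $H^j_c(D,E)=0$ for
$j\leqslant n-q$, and there is an injection
\[
H_c^{n-q+1}(D,E)\hookrightarrow H^{q-1}(D,E^\vee\otimes\omega)'
\]
which is natural for inclusions of such open sets.
\end{lem}

\begin{proof}
Cover $D$ by countably many Stein domains $V_k$, and let $C^\bullet$ be the \v{C}ech
complex of $E^\vee\otimes\omega$ for this cover. By Kiehl's Theorem B and
Paragraph~\ref{par:open}, this Fr\'echet complex computes
$H^\bullet(D,E^\vee\otimes\omega)$ together with its topology.

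The sheaf $E$ has a left resolution by direct sums of its extensions by zero from the
intersections $V_{k_0}\cap\dots\cap V_{k_i}$. The functor $R\Gamma_c$ commutes with
direct sums and has finite cohomological dimension. So Paragraph~\ref{par:serre} gives
\[
H_c^{n-i}(D,E)\cong H_i((C^\bullet)').
\]
It remains to show that $H_i((C^\bullet)')\to H^i(C^\bullet)'$ is injective for
$i\geqslant q-1$. In this range $d(C^i)=Z^{i+1}$ is closed. By the open mapping
theorem, a continuous functional on $C^i$ which kills $Z^i$ comes from a continuous
functional on $Z^{i+1}$. This extends to $C^{i+1}$ by Hahn--Banach. So the original
functional is a boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Combine Theorem~\ref{thm:main}(ii) with Lemma~\ref{lem:dual} for $D=X$.
\end{proof}

\begin{lem}\label{lem:concavebump}
Let $F$ be a coherent sheaf on $X$ of depth $d$. In the situation of
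Lemma~\ref{lem:bump}, put $S=A_c(t')\setminus A_c(t)$. Then $H^j_c(S,F)=0$ for
$j\leqslant d-q$.
\end{lem}

\begin{proof}
By shrinking the box of $U_\alpha$, we find a chart $U\subseteq U_\alpha$ which
contains $S$ and is contained in an affinoid. That affinoid is regular. By the
Auslander--Buchsbaum formula, $F|_U$ has a left resolution of length $\leqslant n-d$ by
vector bundles. So it suffices to show that $H^j_c(S,E)=0$ for $j\leqslant n-q$ and
every vector bundle $E$ on $U$.

Write $S=D_0\setminus D_1$, where $(D_0,D_1)$ is the $q$-Runge pair in $U$ given by
Lemma~\ref{lem:bump}. By Lemma~\ref{lem:dual}, $H^j_c(D_a,E)=0$ for $j\leqslant n-q$.
The dual of a map with dense image is injective, so the same Lemma shows that
$H_c^{n-q+1}(D_1,E)\to H_c^{n-q+1}(D_0,E)$ is injective. We conclude by the exact
sequence
\[
H^j_c(D_0,E)\to H^j_c(S,E)\to H^{j+1}_c(D_1,E)\to H^{j+1}_c(D_0,E).\qedhere
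\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
We may assume that $F\neq0$. Let $\varphi$, $a$ and $c_0$ be as in
Paragraph~\ref{par:defs}, and put $d=\depth F$. Apply Paragraph~\ref{par:bumps} to a
compact interval $I\subset(a,c_0)$. The sets $Z(t)=X\setminus A_c(t)$ are compact. For
a single bump we have $Z(t)\setminus Z(t')=S$, and hence an exact sequence
\[
H^j_c(S,F)\to H^j(Z(t),F)\to H^j(Z(t'),F)\to H^{j+1}_c(S,F).
\]
By Lemma~\ref{lem:concavebump} the middle map is bijective for $j<d-q$. Composing
finitely many bumps, we see that in these degrees all the restriction maps between the
groups $H^j(\{\varphi\geqslant c\},F)$, for $a<c<c_0$, are bijective.

For $a\leqslant c_1<c_0$, the open set $\{\varphi>c_1\}$ is exhausted by the compact
sets $\{\varphi\geqslant c\}$ as $c\downarrow c_1$. The Milnor sequence therefore
identifies $H^j(\{\varphi>c_1\},F)$ with this common group, for $j<d-q$. Take first
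$c_1=a$ and then any $c_1\in(a,c_0)$. We find that
\[
H^j(X,F)\to H^j(\{\varphi>c_1\},F)
\]
is bijective for $j<d-q$. The set $\{\varphi>c_1\}$ is relatively compact in $X$, so
both groups are finite-dimensional by Lemma~\ref{lem:CS}.
\end{proof}

\end{document}
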